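# Infinitely many contractible closed orbits on fiberwise convex hypersurfaces

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $M$ be a closed manifold such that $\pi_2(M)\otimes\mathbb Q\neq0$ and $\pi_1(M)$ has a linear representation with infinite image. We prove that every fiberwise convex hypersurface around the zero section of $T^*M$ carries infinitely many geometrically distinct closed Reeb orbits that are contractible in $M$. Equivalently, every Finsler metric on $M$ has infinitely many contractible closed geodesics. No genericity, reversibility or curvature assumption is made. In dimension at most four it suffices that $\pi_1(M)$ is infinite and $\pi_2(M)\neq0$.

## Introduction

Let $M$ be a closed connected manifold of dimension $m$, with fundamental group $\pi$. Call a hypersurface $\Sigma\subset T^*M$ *fiberwise convex* if it meets each fiber in a closed, positively curved hypersurface enclosing the origin. Then $\Sigma$ is the unit cosphere bundle of a Finsler metric $F$, and its Reeb flow is the geodesic flow of $F$. Two closed geodesics are *geometrically distinct* if they are not iterates of one simple closed orbit of this flow.

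Hofer and Viterbo [HV] found one closed orbit on every fiberwise starshaped hypersurface. Heistercamp [He] bounded the growth of closed orbits from below in two ways: by the conjugacy classes of $\pi$ for every $\Sigma$, and by the homology of the free loop space for generic $\Sigma$. The first bound says nothing about contractible orbits. The second gives nothing when the Betti numbers of the loop space are bounded.

Without genericity, infinitely many contractible closed geodesics are known to exist if the Betti numbers of the space of contractible loops are unbounded [GM, McL, HM], or if $\pi$ has unsolvable word problem [Na]. Neither criterion applies to the product of $S^2$ with a torus or with a hyperbolic manifold.

For finite $\pi$, the Riemannian problem was solved recently [OAI, CDZ]. The Finsler statement is false there, by Katok's metrics on $S^2$ and $\mathbb CP^n$ [Ka, Zi]. Duan and Xie [DX] determined the cohomology of the universal cover of any such exception, and asked whether exceptions with infinite $\pi$ exist. We show that for a large class of manifolds an infinite fundamental group rules out Katok's phenomenon already among contractible orbits.

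### Formulation of the results

**Theorem A.** *Assume that $\pi_2(M)\otimes\mathbb Q\neq0$ and that some homomorphism $\pi\to GL_e(\mathbb C)$ has infinite image. Then every Finsler metric on $M$ has infinitely many geometrically distinct contractible closed geodesics.*

The condition on $\pi$ holds if $\pi$ is an infinite subgroup of $GL_e(\mathbb C)$, and also if a finite cover of $M$ has positive first Betti number.

**Theorem B.** *The same conclusion holds if $m\le4$, $\pi$ is infinite and $\pi_2(M)\neq0$.*

Adding the theorem of Chen, Deng and Zhang [CDZ] on finite fundamental groups gives the following.

**Corollary.** *Assume either that $\pi$ is linear over $\mathbb C$ and $\pi_2(M)\otimes\mathbb Q\ne0$, or that $m\le4$ and $\pi_2(M)\neq0$. Then every Riemannian metric on $M$ has infinitely many geometrically distinct contractible closed geodesics.*

Here is the plan of the proof. Suppose that there are only finitely many contractible closed geodesics. We first construct a mod $p$ loop homology class $\Theta$ whose powers $\Theta^n$ appear at length $n\tau+O(1)$. We then prove two incompatible statements.

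1. Modulo loops of length less than $s$, where $s<n\tau$, the class $\Theta^n$ does not lift to an infinite regular cover of $M$. From a lift we would obtain a wall of short loops, and inserting this wall repeatedly into a path that crosses it would give based cycles that are too short.
2. In suitable long windows of lengths, the $S^1$-equivariant homology of an infinite cover is free over the group ring. This forces $\Theta^n$ to lift.

*Remark.* Several ingredients come from elsewhere. Bounding a quantity that is monotone by Smith theory, and exploiting the equality case, is the strategy of Shelukhin [Sh] and of Çineli–Ginzburg–Gürel [CGG]. It is used for closed geodesics in [OAI] and, with large primes, in [CDZ]. The vanishing of loop homology twisted by $\pi_2$ is due to Ritter [Ri] and Albers–Frauenfelder–Oancea [AFO]. Division rings are attached to congruence subgroups as in Farkas–Linnell [FL]. The insertion of loops is the operation behind the Chas–Sullivan bracket [CS]. Levels of powers of a loop homology class are studied in [GH, HR], and Lemma 3.1 is a form of Bangert's trick.

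### Two questions

I. We do not treat manifolds with $\pi_2(M)\otimes\mathbb Q=0$. Does Theorem A hold for every non-aspherical $M$ with infinite fundamental group?

II. Convexity is used throughout. Does Theorem A hold for all fiberwise starshaped hypersurfaces?

Chapter 1 collects the tools, and Chapter 2 constructs $\Theta$. Statements 1 and 2 above are proved in Chapters 3 and 4. The theorems follow in Chapter 5, and Chapter 6 gives examples.

## Chapter 1. Definitions and tools

### 1.1 The free loop space

Let $\Lambda$ be the space of contractible $W^{1,2}$-loops in $M$, and put
$$\Lambda^t=\Big\{\gamma\in\Lambda \;\Big|\; \int_0^1F(\dot\gamma)^2<t^2\Big\}.$$
A compact family of loops of length $<t$ can be reparametrized into $\Lambda^t$ without moving base points. We therefore measure chains by length, and ignore parametrizations when concatenating. The $j$-fold iteration map is denoted by $\psi_j$.

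We have $\pi_1(\Lambda)=\pi_2(M)\rtimes\pi$. The map $\psi_j$ is multiplication by $j$ on $\pi_2(M)$ and the identity on $\pi$. Put $A=\pi_2(M)/\text{torsion}$. We use two covers of $\Lambda$.

- $\widetilde\Lambda$ is the free loop space of the universal cover $\widetilde M$.
- $\widehat\Lambda$ is the space of *capped loops*. These are loops with a spanning disc, two discs being identified if they differ by a torsion class. Capped loops can be concatenated.

The fibers of $\Lambda$ and $\widehat\Lambda$ over the base point of $M$ are $\Omega$ and $\widehat\Omega$.

The circle action on $\Lambda$ has fixed points. Hence a $\pi_1(\Lambda)$-module $V$ is also a local system on the Borel construction. For invariant pairs there is a Gysin sequence, natural in $V$:
$$\cdots\to H^{S^1}_{d-1}\xrightarrow{\ \mathrm{tr}\ }H_d\to H^{S^1}_d\xrightarrow{\ u\ }H^{S^1}_{d-2}\to\cdots\tag{1}$$

### 1.2 Finitely many closed geodesics

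In Chapters 1–5 we assume:

**(F)** *There are only finitely many geometrically distinct contractible closed geodesics.*

This passes to finite covers, so we may assume that $M$ is oriented. The contractible closed geodesics are the iterates $c_i^j$ of finitely many contractible ones, $c_1,\dots,c_\kappa$. Let $c_i$ have length $\ell_i$ and mean index $\Delta_i$, and let it cover a simple orbit $\nu_i$ times.

The relative homology across a critical level is the sum of the local homologies of the critical circles at that level. We use the following results of Bott [Bo] and Gromoll–Meyer [GM]; see [Ra, BL, Lu] for Finsler metrics. Being local, they also hold in covers.

**(GM1)** The local homology of $c_i^j$ is finitely generated, and it vanishes in degree $d$ if $|d-j\Delta_i|>3m$. Up to a shift in degree, only finitely many groups occur as $j$ varies.

**(GM2)** If $c$ has mean index zero, there is $n_0$ such that $\psi_j$ maps the local homology of $c$ isomorphically onto that of $c^j$ for all $j$ prime to $n_0$.

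We also use the homological vanishing theorem of Bangert and Klingenberg [BK, Theorem 2]. Its proof only cuts and concatenates compact families of loops, so it applies to the Finsler manifold $\widetilde M$.

**(BK)** For $h\in H_*(\widetilde\Lambda,\widetilde\Lambda^t)$ and $n_0\ge1$ there is $j$ prime to $n_0$ with $\psi_{j*}h=0$ in $H_*(\widetilde\Lambda,\widetilde\Lambda^{jt})$. The same then holds for all multiples of $j$.

**Lemma 1.1.** *There are a ring $R=\mathbb Z[1/N]$ and a constant $C$ such that:*

(i) *$C_*(\widetilde\Lambda;R)$ is chain equivalent to a complex of finitely generated free $R\pi$-modules;*

(ii) *$\dim H_d(\Lambda;U)\le C\dim U$ for all $d$ and all finite-dimensional $\mathbb Q\pi$-modules $U$.*

*Proof.* As in [BK], closed geodesics of mean index zero have no rational local homology in $\widetilde\Lambda$. Otherwise choose such a geodesic $c$, of length $\ell$, with a non-zero local class $h$ of the largest possible degree $q$. For large $j$, no geodesic longer than $j\ell$ has rational local homology in degree $q+1$, by maximality and (GM1). So by (GM2), $\psi_{j*}h\ne0$ in $H_q(\widetilde\Lambda,\widetilde\Lambda^{j\ell};\mathbb Q)$ for all large $j$ prime to $n_0$. This contradicts (BK).

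By (GM1), these local homologies vanish over $R$ for a suitable $N$. The iterates of the $c_i$ with $\Delta_i>0$ contribute boundedly many generators in each degree, which gives (ii). Moreover, for each $d$ the pair $(\widetilde\Lambda,\widetilde\Lambda^t)$ has no $R$-homology in degrees $\le d$ once $t$ is large. Since $\Lambda^t$ has the homotopy type of a finite complex, (i) follows. ∎

### 1.3 Cochains with values in based loops

Triangulate $M$ and order the vertices. A *system* $\mathcal N$ assigns a chain complex $\mathcal N(\sigma)$ to each simplex, and functorially a quasi-isomorphism $\mathcal N(\sigma)\to\mathcal N(\sigma')$ to each inclusion $\sigma\subset\sigma'$. Its *stalk* is the graded $\pi$-module $H_*(\mathcal N(\sigma))$. Every $\pi$-module defines a system.

Let $\mathbb H_*(\mathcal N)$ be the homology of the complex of simplicial cochains with values in $\mathcal N$, which in degree $d$ is $\bigoplus_\sigma\mathcal N(\sigma)_{d+\dim\sigma}$. For a system of algebras it carries the cup product. Filtering by $\dim\sigma\le m$ gives two facts.

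**(T1)** A composite of $m+1$ maps of systems, each zero on stalks, is zero on $\mathbb H_*$.

**(T2)** A product of $m+1$ classes, each with value zero in the stalk, is zero.

Let $\mathcal C(\sigma)$ be the singular chain algebra of the monoid of continuous families $(\gamma_q)$, where $q$ runs over the closed star of $\sigma$ and $\gamma_q$ is a contractible Moore loop at $q$. The stalk of $\mathcal C$ is $H_*(\Omega)$. Capping with the fundamental cycle of $M$ and evaluating the families defines a map
$$\mathbb H_d(\mathcal C\otimes U)\xrightarrow{\ \cong\ }H_{d+m}(\Lambda;U).\tag{2}$$
It is an isomorphism because it induces Poincaré duality on the second pages of the spectral sequences over $M$; compare [CJY]. It does not increase lengths, and the value in the stalk corresponds to intersection with the fiber $\Omega$. Capped loops give a system $\widehat{\mathcal C}$ with the same properties.

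## Chapter 2. A non-nilpotent class

Put $L_d=\pi_{d+1}(M)\otimes\mathbb Q$ for $d\ge1$, and $L=\bigoplus L_d$. Symmetric powers are graded.

**Lemma 2.1.** *Over $\mathbb Q$ there are a system $\mathcal L$ with stalk $L$ and a quasi-isomorphism $\bigoplus_r\mathrm{Sym}^r\mathcal L\to\mathcal C$ extending the Hurewicz map. The same holds for $\widehat{\mathcal C}$ and $L_{\ge2}$.*

*Proof.* By the theorems of Milnor–Moore and Poincaré–Birkhoff–Witt, symmetrized products give $\bigoplus\mathrm{Sym}^rL\cong H_*(\Omega;\mathbb Q)$. The map $\gamma\mapsto\gamma\cdot\gamma$ induces an endomorphism $\phi$ of $\mathcal C$, which acts on $\mathrm{Sym}^rL$ by $2^r$. Hence $\mathcal C$ is quasi-isomorphic to the sum of its localizations at the prime ideals $(\phi-2^r)$ of $\mathbb Q[\phi]$. Let $\mathcal L$ be a projective model of the summand $r=1$. It maps to $\mathcal C$, and symmetrized products give the quasi-isomorphism. ∎

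**Proposition 2.2.** *$L$ is finite-dimensional.*

*Proof.* For $d\ge1$ let $\mathcal L'=\tau_{\ge d}\mathcal L$, and let $\mathcal T$ be $\mathcal L/\mathcal L'$ shifted down by one. Then $\mathcal L'$ is quasi-isomorphic to the mapping fiber $\mathcal L\oplus\mathcal T$. So $\mathrm{Sym}^r\mathcal L'$ is quasi-isomorphic to a filtered system $\mathcal F^0\supset\mathcal F^1\supset\cdots$ with
$$\mathcal F^i/\mathcal F^{i+1}=\mathrm{Sym}^{r-i}\mathcal L\otimes\mathrm{Sym}^i\mathcal T.\tag{3}$$
Over one simplex, the mapping fiber is the sum of $\mathcal L'$ and the fiber of an identity map. The standard contraction of the Koszul complex of the latter removes one factor $\mathcal T$. Thus $\mathcal F^{i+1}\to\mathcal F^i$ is zero on stalks.

*Step 1: each $L_d$ is finite-dimensional.* Suppose that $d$ is the least degree where this fails. Call a system $\mathcal N$ *finite* if $U\mapsto\mathbb H_*(\mathcal N\otimes U)$ commutes with direct products. By Lemma 1.1(i) and Lemma 2.1, each $\mathrm{Sym}^r\mathcal L$ is finite. Since $\mathcal T$ has finite-dimensional stalk, (3) shows that each $\mathrm{Sym}^r\mathcal L'$ is finite.

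Exhaust $L_d$ by finite-dimensional subspaces $W_1\subset W_2\subset\cdots$. For each $n$ choose linear maps $\varphi^n_0,\dots,\varphi^n_m\colon L_d/W_n\to\mathbb R$ whose values on a basis are algebraically independent. Let $U_n$ be the algebra of all real functions on $\pi$. Define equivariant maps
$$\varphi_i\colon L_d\to U_n,\qquad\varphi_i(w)(g)=\varphi_i^n(g^{-1}w),$$
and view them as chain maps on $\mathcal L'$.

Let $E$ be the graded commutative algebra on generators $\xi_0,\dots,\xi_m$ of degree $d-1$, with $\xi_i^2=0$. Consider the system of algebras
$$\mathcal K(U_n)=\mathrm{Sym}\,\mathcal L'\otimes E\otimes U_n,$$
whose differential is the $E\otimes U_n$-linear derivation with $v\mapsto\partial v+\sum_i\varphi_i(v)\xi_i$ for $v\in\mathcal L'$.

Take a subspace $W'\subset L_d$ of dimension $\dim W_n+m+1$. For every $g\in\pi$, the image of $g^{-1}W'$ in $L_d/W_n$ has dimension at least $m+1$. So the $\varphi^n_i$ are linearly independent over $\mathbb R$ on it. Hence there are $a_i\in W'\otimes U_n$ with $\varphi_l(a_i)=\delta_{li}$. Thus each $\xi_i$ is zero in the stalk. By (T2), $\xi=\xi_0\cdots\xi_m$ vanishes in $\mathbb H_*(\mathcal K(U_n))$.

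Now let $U=\prod_nU_n$. The part of $\mathcal K(U)$ of word length $m+1$ is a direct summand. It is a finite extension of shifts of the systems $\mathrm{Sym}^r\mathcal L'\otimes U$. By finiteness, $\xi$ vanishes in $\mathbb H_*(\mathcal K(U))$, and hence in the stalk.

A chain with boundary $\xi$ involves only finitely many cycles of $\mathcal L'_d$, and their classes lie in some $W_n$. Evaluate the coefficients at $1\in\pi$ in the factor $U_n$. There all $\varphi_i$ vanish on $W_n$, so the coefficient of $\xi$ in the boundary is $0$ rather than $1$. This is a contradiction.

*Step 2: $\dim L_d$ grows at most polynomially.* By Step 1, the manifold $\widetilde M$ has finite-dimensional rational homology. So its minimal Quillen model is free on finitely many generators. Each $g\in\pi$ acts on $L$ through an endomorphism of this model. Such an endomorphism is determined by a fixed number of parameters, and its matrix entries in degree $d$ are polynomials of degree $\le d$ in them. Put $r=m+1$. It follows that the image $U$ of $\mathbb Q\pi$ in $\mathrm{End}(\mathrm{Sym}^rL_d)$ has dimension bounded by a polynomial in $d$.

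Let $\pi$ act on $U$ by inverse right multiplication. The lowest homology group $\mathbb H_{rd-m}(\mathcal F^0\otimes U)$ is
$$H^m(M;\mathrm{Sym}^rL_d\otimes U)=U\otimes_\pi\mathrm{Sym}^rL_d=\mathrm{Sym}^rL_d .$$
By (T1), it injects into $\mathbb H_{rd-m}(\mathcal F^0/\mathcal F^{m+1}\otimes U)$. So (3) and Lemma 1.1(ii) give
$$\binom{\dim L_d}{m+1}\le(m+1)\,C\,(1+\dim L_{<d})^m\dim U.$$
Apply this to those $d$ with $\dim L_d\ge\dim L_i$ for all $i<d$. It bounds $\dim L_d$ by a polynomial in $d$ for these degrees, and hence for all degrees.

The rational homotopy of a simply connected space with finite-dimensional rational homology is either finite-dimensional or grows exponentially [FHT, §33]. This finishes the proof. ∎

**Proposition 2.3.** *After enlarging $N$, the $R$-module $H_*(\widetilde M;R)$ is finitely generated.*

*Proof.* Call an $R\pi$-module a *lattice* if it is finitely generated and free over $R$. If $R$ is of type $FP_j$ over $R\pi$, then so is every lattice.

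Let $P$ be a non-negative complex of finitely generated projective $R\pi$-modules. Killing its homology degree by degree shows the following (compare [Br, VIII.4]).

- (a) If $H_i(P)$ is of type $FP_{j-i}$ for $1\le i\le j$, then $H_0(P)$ is of type $FP_{j+1}$.
- (b) If $H_i(P)$ is of type $FP_{j+1-i}$ for all $i<j$, then $H_j(P)$ is finitely generated.

Assume that $H_i(\widetilde M;R)$ is a lattice for $i\le j$; this holds for $j=1$. Repeated use of (a) shows that $R$ is of type $FP_{j+1}$. By Serre's theory of classes, $H_i(\widetilde\Lambda,\widetilde M;R)$ is finitely generated over $R$ for $i<j$. After enlarging $N$ these modules are lattices. By Lemma 1.1(i) and (b), the module $H=H_j(\widetilde\Lambda,\widetilde M;R)$ is finitely generated over $R\pi$.

By Proposition 2.2, $H$ has finite rank. Since $\pi$ is finitely generated, $H/\text{torsion}$ becomes a lattice after enlarging $N$, and is then finitely presented over $R\pi$. So the torsion submodule of $H$ is finitely generated over $R\pi$, and one integer kills it. After enlarging $N$ once more, $H$ is a lattice.

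The image of the evaluation map $H\to H_{j+1}(\widetilde M;R)$ contains the Hurewicz image. By Serre's theory, the Hurewicz map in this degree has finitely generated cokernel. So $H_{j+1}(\widetilde M;R)$ is finitely generated, and is a lattice after enlarging $N$. The induction ends at $j=m$. ∎

From now on assume that $A\ne0$. The top non-zero rational homotopy group of a rationally elliptic space has odd degree [FHT, §32]. So the largest $D$ with $L_D\neq0$ is even. Enlarge $N$ so that $\pi_2(M)\otimes R$ and $\pi_{D+1}(M)\otimes R$ are lattices.

**Proposition 2.4.** *The following holds for all large primes $p$. Let $M'\to M$ be a finite cover whose fundamental group acts trivially on $\pi_{D+1}(M)\otimes\mathbb F_p$. Then, over $M'$, there is a class $\Theta\in\mathbb H_D(\widehat{\mathcal C};\mathbb F_p)$ whose value $\theta\in H_D(\widehat\Omega;\mathbb F_p)$ is not nilpotent.*

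*Proof.* The system $\tau_{\ge D}\mathcal L$ has stalk $L_D$. So Lemma 2.1 gives a class in $\mathbb H_D(\widehat{\mathcal C}\otimes L_D^*)$ whose value in the stalk is the Hurewicz map. After enlarging $N$, this class is defined over $R$ and has the same property there. Reduce it mod $p$, pull it back to $M'$, and evaluate the coefficient on a basis element $f\colon S^{D+1}\to\widetilde M$. This gives $\Theta$, and $\theta$ is the Hurewicz image of the adjoint of $f$.

By Propositions 2.2 and 2.3, $\widetilde M$ is $R$-equivalent to a finite, rationally elliptic complex. By McGibbon–Wilkerson [MW], for large $p$ the space $\Omega$ is $p$-locally a product of odd spheres and of loop spaces of odd spheres. Thus $H^*(\Omega;\mathbb Z_{(p)})$ is an exterior algebra tensored with a divided power algebra.

For large $p$, the image of $\theta$ in $H_D(\Omega;\mathbb F_p)$ is non-zero. It is spherical, so it annihilates products. Hence one of the divided power generators $x$, of degree $D$, is non-zero on it. Then $\Omega f$ pulls $x^n/n!$ back to a generator of $H^{nD}(\Omega S^{D+1};\mathbb Z_{(p)})$ for every $n$. So $\theta^n\neq0$. ∎

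## Chapter 3. The levels of the powers of $\Theta$

Fix $p$, $M'$ and $\Theta$ as in Proposition 2.4, and put $k=\mathbb F_p$. Primes denote the loop spaces of $M'$, and unspecified coefficients are in $k$. By (2), we view $\Theta^n$ as a class in $H_{nD+m}(\widehat\Lambda')$.

Let $c(n)$ be the infimum of all $t$ such that $\Theta^n$ is represented by loops of length $<t$. Define $b(n)$ in the same way for $\theta^n\in H_*(\widehat\Omega)$. Concatenation shows that $b$ is subadditive, so
$$\tau:=\lim_{n\to\infty}\frac{b(n)}n=\inf_n\frac{b(n)}n .$$

**Lemma 3.1.** *There is a constant $C_1$, independent of $p$ and $M'$, such that $0<\tau\le C_1$ and $c(n)\le n\tau+C_1$ for all large $n$.*

*Proof.* Intersecting with the fiber gives $b(n)\le c(n)$.

Conversely, fix $n$. Conjugating by paths of bounded length, we extend a based cycle representing $\theta^n$ over the star of each vertex. After adding a boundary, $\Theta^n$ is therefore represented by a cochain whose values on vertices have length $\le b(n)+C_0$, with $C_0$ independent of $n$. Each term of its $K$-th cup power has at most $m$ factors on simplices of positive dimension. Hence
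$$c(Kn)\le K\big(b(n)+C_0\big)+O(1)\qquad\text{as }K\to\infty.$$
Multiplying by one of $\Theta,\dots,\Theta^{n-1}$ handles the other exponents. Thus $c(n)/n\to\tau$.

For large $n$, the number $c(n)$ is the length $j\ell_i$ of a geodesic $c_i^j$ with local homology in degree $nD+m$. By (GM1), $\Delta_i>0$ and
$$|c(n)-nD\ell_i/\Delta_i|\le4m\ell_i/\Delta_i.$$
There are only finitely many numbers $D\ell_i/\Delta_i$, so the one that occurs equals $\tau$ once $n$ is large. ∎

**Lemma 3.2 (Wall lemma).** *Let $\overline M\to M'$ be a connected regular cover with infinite deck group $\Gamma$, and let $\overline\Lambda$ be the space of capped loops in $\overline M$. If the image of $\Theta^n$ in $H_*(\widehat\Lambda',\widehat\Lambda'^s)$ is the projection of a class in $H_*(\overline\Lambda,\overline\Lambda^s)$, then $s\ge n\tau$.*

*Proof.* By assumption there is a finite chain $z$ in $\overline\Lambda$ such that $\partial z$ lies in $\overline\Lambda^s$ and the projection of $z$ is a cycle representing $\Theta^n$. Indeed, the correction terms downstairs can be lifted simplex by simplex. The locally finite chain $\sum_{g\in\Gamma}gz$ is the full lift of this cycle, so it is a cycle.

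Let $x\in\overline M$ lie over the base point. Let $S\subset\Gamma$ be the finite set of those $g$ for which some loop of $gz$ is based at $x$. Put
$$Z=\sum_{g\in S}gz,\qquad w=\partial Z=-\sum_{g\notin S}g\,\partial z .$$
The cycle $w$ is the wall. Its loops have length $<s$, and none of them is based at $x$. The intersection of $Z$ with the fiber over $x$ represents $\theta^n$. Since $\overline M$ is not compact, there is a point $y$ at which no loop of $Z$ is based.

Fix a path $\gamma_0$ from $x$ to $y$. Let $P$ be the space of paths $\gamma$ from $x$ to $y$ together with a capping of $\gamma\gamma_0^{-1}$. Let $\Pi$ be a cycle in $P$ of length $<t$, and fix a small $\varepsilon>0$. Consider the map
$$[0,1]\times P\times\overline\Lambda\to\overline M\times\overline M,\qquad(a,\gamma,c)\mapsto(\gamma(a),c(0)).$$
Let $\upsilon$ be the pullback of a Thom cocycle of the diagonal. Near the preimage of the diagonal, let $\mu(a,\gamma,c)\in P$ be obtained by inserting $c$ into $\gamma$ at time $a$, using two short geodesics of length $<\varepsilon$ and adding the cappings.

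After subdivision, the chain $\upsilon\cap([0,1]\times\Pi\times Z)$ lies in the domain of $\mu$. Its boundary has three parts.

- The part at $a=1$ is zero, since no loop of $Z$ is based at $y$.
- The part at $a=0$ is mapped by $\mu$ to a cycle representing $\pm\theta^n\cdot[\Pi]$.
- The remaining part is $\pm\upsilon\cap([0,1]\times\Pi\times w)$. Its image under $\mu$ has length $<t+s+2\varepsilon$.

So $\theta^n\cdot[\Pi]$ is represented by a cycle of length $<t+s+2\varepsilon$.

Start from $\Pi=\gamma_0$, repeat this $K$ times, and close up with $\gamma_0^{-1}$. We obtain
$$Kn\tau\le b(Kn)\le K(s+2\varepsilon)+O(1).$$
Let $K\to\infty$ and then $\varepsilon\to0$. ∎

## Chapter 4. Windows with free equivariant homology

### 4.1 Twisted homology

**Lemma 4.1.** *There is a constant $C_2$, depending only on $(M,F)$, with the following property. Let $M'$ be a finite cover of $M$. Let $V$ be a module over $A\rtimes\pi_1(M')$ on which $[a]-1$ is invertible for every $a\in A\setminus0$. Then $H_*(\Lambda'^t;V)\to H_*(\Lambda'^{t+C_2};V)$ is zero for all $t$.*

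*Proof.* Cover $M$ by small open balls $U_1,\dots,U_q$. Over each ball choose a continuous family of circles $\big(\sigma_x(\vartheta)\big)_{\vartheta\in S^1}$ of loops based at $x$, starting at the constant loop and representing some $a\neq0$ in $A$. Let $c$ bound the lengths of all these loops. Pull the balls and the families back to $M'$.

Let $O'\subset O$ be open subsets of one ball, and write $\Lambda'^t|O$ for the loops based in $O$. Then $\gamma\mapsto\gamma\cdot\sigma_{\gamma(0)}(\vartheta)$ is a homotopy from the inclusion
$$\iota\colon(\Lambda'^t|O,\Lambda'^t|O')\to(\Lambda'^{t+c}|O,\Lambda'^{t+c}|O')$$
to itself, with monodromy $[a]$. Since $A$ is abelian, $[a]-1$ is an automorphism of the local system over $\Lambda'|O$. So $\iota_*=\iota_*\circ[a]$ forces $\iota_*=0$.

Let $O_i$ be the preimage of $U_1\cup\dots\cup U_i$. By excision, a class supported over $O_i$ at level $t$ is supported over $O_{i-1}$ at level $t+c$. Take $C_2=qc$. ∎

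### 4.2 A division ring

Now assume that $\pi\to GL_e(\mathbb C)$ has infinite image. Its matrix entries generate a finitely generated ring. By Cassels [Ca], this ring embeds in $\mathbb Z_p$ for infinitely many primes $p$. Take such a prime, large enough for Proposition 2.4 and not dividing $2N\nu_1\cdots\nu_\kappa$. Then $\pi$ acts on
$$\mathbb Z_p^{\,l}=\mathbb Z_p^{\,e}\oplus\big(\pi_2(M)\otimes\mathbb Z_p\big)\oplus\big(\pi_{D+1}(M)\otimes\mathbb Z_p\big).$$
Let $M'$ be the finite cover given by the kernel of this action mod $p$. Let $\Gamma\subset GL_l(\mathbb Z_p)$ be the image of $\pi_1(M')$. It is infinite. Put $G=A\rtimes\Gamma$, which is a quotient of $\pi_1(\Lambda')$.

Since $A\subset\mathbb Z_p^{\,l}$, the group $G$ embeds in
$$\mathbf G=\left\{\begin{pmatrix}g&pv\\0&1\end{pmatrix}\;\middle|\;g\equiv1\bmod p,\ v\in\mathbb Z_p^{\,l}\right\}.$$
This is a uniform pro-$p$ group, so $G$ is torsion-free. The completed group algebra $k[[\mathbf G]]$ is a Noetherian domain [DDMS, Corollary 7.25]. It therefore has a division ring of fractions $\mathbb D$, and $kG\subset\mathbb D$.

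The map $\psi_p$ induces the endomorphism $(a,g)\mapsto(pa,g)$ of $G$. It extends to the continuous injection $v\mapsto pv$ of $\mathbf G$, hence to an injection of $k[[\mathbf G]]$, and hence to an endomorphism of $\mathbb D$. So pulling back the local system $\mathbb D$ by $\psi_p$ amounts to an extension of scalars. It does not change the dimension of homology.

### 4.3 Smith theory

**Proposition 4.2.** *There is a non-empty open interval $I\subset(0,\infty)$ with the following property. Let $s<s'$ be regular values in $p^jI$, where $j\ge1$, such that $[s,s']$ contains no multiple of $p\ell_1,\dots,p\ell_\kappa$. Then $H^{S^1}_*(\Lambda'^{s'},\Lambda'^s;kG)$ is a free $kG$-module.*

*Proof.* For regular $t$ put $\delta(t)=\dim_{\mathbb D}H_*(\Lambda'^t;\mathbb D)$. By Lemma 4.1, $\delta(t)$ is at most the dimension of $H_*(\Lambda'^{t+C_2},\Lambda'^t;\mathbb D)$. By (F) and (GM1), this is bounded. Let $I$ be an interval of regular values on which $\delta$ is maximal.

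*Step 1: $u$ is surjective on $H^{S^1}_*(\Lambda'^t;\mathbb D)$ for regular $t\in p^jI$, $j\geq1$.*

Write $X=\Lambda'^t$ and $a_d=\dim H^{S^1}_d(X;\mathbb D)$. By (1), $\delta(t)=\dim\ker u+\dim\operatorname{coker}u$. Telescoping gives $\dim\ker u-\dim\operatorname{coker}u=a_d+a_{d-1}$ for large $d$.

The Borel construction for $\mathbb Z/p$ is a circle bundle over that for $S^1$, with Euler class $pu=0$. So $a_d+a_{d-1}=\dim H_d^{\mathbb Z/p}(X;\mathbb D)$.

The space $X$ is $\mathbb Z/p$-homotopy equivalent to a finite-dimensional manifold of broken geodesics. For large $d$ we may therefore replace $X$ by its fixed set $X^{\mathbb Z/p}$. Since $G$ is torsion-free, the local system on $B\mathbb Z/p\times X^{\mathbb Z/p}$ is trivial along the first factor. Hence
$$a_d+a_{d-1}=\dim H_*(X^{\mathbb Z/p};\mathbb D).$$
The set $\psi_p(\Lambda'^{t/p})$ is open and closed in $X^{\mathbb Z/p}$, and $t/p$ is again regular. By Section 4.2 we get, for every regular $t$,
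$$\delta(t)\ge\delta(t/p)+2\dim\operatorname{coker}u.$$
For $t\in p^jI$, apply this $j$ times. The maximality of $\delta$ on $I$ gives $\operatorname{coker}u=0$.

*Step 2: the connecting maps vanish.*

Choose regular values $s=t_0<\dots<t_q=s'$ separating the critical values. Each critical circle with length in $[s,s']$ has a stabilizer $\mathbb Z/\nu$ with $p\nmid\nu$. Its Borel construction is $B\mathbb Z/\nu$. On this space the local systems coming from $G$ are trivial, and $u=0$ mod $p$. A small invariant neighborhood of the circle deforms onto it. So $H^{S^1}_*(\Lambda'^{t_{i+1}},\Lambda'^{t_i};kG)$ is free over $kG$ and is killed by $u$.

Assume inductively that $H^{S^1}_*(\Lambda'^{t_i},\Lambda'^s;kG)$ is free. The connecting map of the triple factors as
$$H^{S^1}_{*+1}(\Lambda'^{t_{i+1}},\Lambda'^{t_i})\to H^{S^1}_*(\Lambda'^{t_i})\to H^{S^1}_*(\Lambda'^{t_i},\Lambda'^s).$$
With coefficients in $\mathbb D$, the operator $u$ is surjective on the middle group by Step 1, and nilpotent on the last group. So the connecting map is zero over $\mathbb D$.

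Over $kG$ the connecting map is a matrix between free modules, and tensoring it with $\mathbb D$ gives the connecting map over $\mathbb D$. Since $kG\subset\mathbb D$, the matrix is zero. Thus $H^{S^1}_*(\Lambda'^{t_{i+1}},\Lambda'^s;kG)$ is an extension of free modules, and so it is free. ∎

## Chapter 5. Proofs of Theorem A and Theorem B

### 5.1 Proof of Theorem A

Assume (F). The constant $C_3=2C_1+C_2+4$ does not depend on $p$. Choose $p$ as in Section 4.2 and so large that
$$\sum_{i=1}^\kappa\frac{C_3}{p\ell_i}<1.$$
Let $M'$, $\Gamma$, $G$, $\Theta$, $\tau$ and $I$ be the associated objects.

For large $j$, the interval $p^jI$ contains a closed interval of length $C_3$ that contains no multiple of any $p\ell_i$. Since $\tau\le C_1$, this interval contains $[n\tau-2,\;n\tau+C_1+C_2+2]$ for some $n$. By taking $j$ large we make $n$ large enough for Lemma 3.1. In this last interval choose regular values
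$$s<n\tau,\qquad s'>n\tau+C_1+C_2+1.$$
Put $W=(\Lambda'^{s'},\Lambda'^s)$. By Proposition 4.2, the module $Q=H_*^{S^1}(W;kG)$ is free. Therefore
$$H^{S^1}_*(W;V)=Q\otimes_{kG}V\qquad\text{for every }kG\text{-module }V.\tag{4}$$

The homology of $\widehat\Lambda'$ is that of $\Lambda'$ with coefficients in $k[A]=k[G/\Gamma]$. Let $K$ be the field of fractions of the domain $k[A]$. It is a $kG$-module to which Lemma 4.1 applies.

By Lemma 3.1, $\Theta^n$ is represented below the level $s'-C_2$. Let $T\in H_*(W;k[A])$ be the resulting relative class. By Lemma 4.1, its image in $H_*(W;K)$ is zero. By (4), the map $H^{S^1}_*(W;k[A])\to H^{S^1}_*(W;K)$ is injective. So $T$ maps to zero in $H^{S^1}_*(W;k[A])$. By (1), $T=\mathrm{tr}(T')$ for some $T'\in Q\otimes_{kG}k[A]$.

The map $Q\to Q\otimes_{kG}k[A]$ is onto. Lifting $T'$ and applying the transfer, we see that $T$ is the image of a class in $H_*(W;kG)$. This group is $H_*(\overline\Lambda^{s'},\overline\Lambda^s)$, where $\overline\Lambda$ is the space of capped loops in the $\Gamma$-cover of $M'$.

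Since $\Gamma$ is infinite, Lemma 3.2 gives $s\ge n\tau$. This contradicts the choice of $s$. ∎

### 5.2 Proof of Theorem B

A surface with infinite fundamental group is aspherical, so $m$ is $3$ or $4$. We may assume that $M$ is oriented.

For $m=3$, duality gives $\pi_2(M)\cong H^1(\pi;\mathbb Z\pi)$. For $m=4$, it gives an exact sequence
$$0\to H^2(\pi;\mathbb Z\pi)\to\pi_2(M)\to\mathrm{Hom}_\pi(\pi_2(M),\mathbb Z\pi).$$
The groups $H^1(\pi;\mathbb Z\pi)$ and $H^2(\pi;\mathbb Z\pi)$ are torsion-free [Ge, §13.5 and §13.7]. So $\pi_2(M)$ is torsion-free, and $\pi_2(M)\otimes\mathbb Q\neq0$.

Assume (F). By Proposition 2.2, the complex $C=C_*(\widetilde M;\mathbb Q)$ has finite-dimensional homology. So $\mathrm{Hom}(C,\mathbb Q\pi)$ is quasi-isomorphic to $C^*\otimes\mathbb Q\pi$, on which the diagonal action can be untwisted. Taking cohomology of $\pi$ gives
$$H^*(\pi;\mathbb Q\pi)\otimes H^*(\widetilde M;\mathbb Q)\cong H^*_c(\widetilde M;\mathbb Q)\cong H_{m-*}(\widetilde M;\mathbb Q).$$
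Hence $H^*(\pi;\mathbb Q\pi)$ is one-dimensional. It lies in degree $1$ or $2$, because $\pi$ is infinite and $H^2(\widetilde M;\mathbb Q)\ne0$.

In the first case $\pi$ has two ends, so it is virtually infinite cyclic. In the second case $\pi$ is virtually a surface group, by Bowditch's theorem [Bow]. In both cases $\pi$ is an infinite linear group, and Theorem A contradicts (F). ∎

## Chapter 6. Evaluation

**Products.** Let $B$ be a closed aspherical manifold of positive dimension with fundamental group linear over $\mathbb C$. Examples are tori, solvmanifolds and closed locally symmetric spaces of non-compact type. For $M=\mathbb CP^n\times B$ we have $\Lambda\simeq\Lambda\mathbb CP^n\times B$, so the Betti numbers of $\Lambda$ are bounded over every field. Theorem A nevertheless applies to every Finsler metric on $M$, including perturbations of a product with a Katok metric. It applies equally to all $\mathbb CP^n$-bundles over $B$.

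**Low dimensions.** Theorem B covers all closed non-aspherical $3$-manifolds with infinite fundamental group. It also covers all $S^2$-bundles over surfaces of positive genus.

**The hypotheses.** Neither hypothesis of Theorem A can simply be deleted. Katok's metrics on $\mathbb CP^n$ have finitely many closed geodesics, and a metric of non-positive curvature has no contractible closed geodesic.

## Bibliography

[AFO] P. Albers, U. Frauenfelder, A. Oancea, Local systems on the free loop space and finiteness of the Hofer–Zehnder capacity, *Math. Ann.* 367 (2017).

[BK] V. Bangert, W. Klingenberg, Homology generated by iterated closed geodesics, *Topology* 22 (1983).

[BL] V. Bangert, Y. Long, The existence of two closed geodesics on every Finsler 2-sphere, *Math. Ann.* 346 (2010).

[Bo] R. Bott, On the iteration of closed geodesics and the Sturm intersection theory, *Comm. Pure Appl. Math.* 9 (1956).

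[Bow] B. Bowditch, Planar groups and the Seifert conjecture, *J. reine angew. Math.* 576 (2004).

[Br] K. Brown, *Cohomology of Groups*, Springer, 1982.

[Ca] J. W. S. Cassels, An embedding theorem for fields, *Bull. Austral. Math. Soc.* 14 (1976).

[CDZ] Z. Chen, S. Deng, H. Zhang, Infinitely many closed geodesics on manifolds with finite fundamental group, arXiv:2612.19995.

[CGG] E. Çineli, V. Ginzburg, B. Gürel, Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures, arXiv:2410.13093.

[CJY] R. Cohen, J. Jones, J. Yan, The loop homology algebra of spheres and projective spaces, *Progr. Math.* 215 (2004).

[CS] M. Chas, D. Sullivan, String topology, arXiv:math/9911159.

[DDMS] J. Dixon, M. du Sautoy, A. Mann, D. Segal, *Analytic Pro-p Groups*, 2nd ed., Cambridge, 1999.

[DX] H. Duan, D. Xie, Closed geodesics and the growth of free loop homology, arXiv:2612.43137.

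[FHT] Y. Félix, S. Halperin, J.-C. Thomas, *Rational Homotopy Theory*, Springer, 2001.

[FL] D. Farkas, P. Linnell, Congruence subgroups and the Atiyah conjecture, *Contemp. Math.* 420 (2006).

[Ge] R. Geoghegan, *Topological Methods in Group Theory*, Springer, 2008.

[GH] M. Goresky, N. Hingston, Loop products and closed geodesics, *Duke Math. J.* 150 (2009).

[GM] D. Gromoll, W. Meyer, Periodic geodesics on compact Riemannian manifolds, *J. Differential Geom.* 3 (1969).

[He] M. Heistercamp, *The Weinstein conjecture with multiplicities on spherizations*, thesis, Bruxelles and Neuchâtel, 2011.

[HM] U. Hryniewicz, L. Macarini, Local contact homology and applications, *J. Topol. Anal.* 7 (2015).

[HR] N. Hingston, H.-B. Rademacher, Resonance for loop homology of spheres, *J. Differential Geom.* 93 (2013).

[HV] H. Hofer, C. Viterbo, The Weinstein conjecture in cotangent bundles and related results, *Ann. Scuola Norm. Sup. Pisa* 15 (1988).

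[Ka] A. Katok, Ergodic perturbations of degenerate integrable Hamiltonian systems, *Izv. Akad. Nauk SSSR* 37 (1973).

[Lu] G. Lu, Methods of infinite dimensional Morse theory for geodesics on Finsler manifolds, *Nonlinear Anal.* 113 (2015).

[McL] M. McLean, Local Floer homology and infinitely many simple Reeb orbits, *Algebr. Geom. Topol.* 12 (2012).

[MW] C. McGibbon, C. Wilkerson, Loop spaces of finite complexes at large primes, *Proc. Amer. Math. Soc.* 96 (1986).

[Na] A. Nabutovsky, Fundamental group and contractible closed geodesics, *Comm. Pure Appl. Math.* 49 (1996).

[OAI] OpenAI, Infinitely many closed geodesic images on every Riemannian sphere, preprint, 2026.

[Ra] H.-B. Rademacher, *Morse-Theorie und geschlossene Geodätische*, Bonner Math. Schriften 229, 1992.

[Ri] A. Ritter, Novikov-symplectic cohomology and exact Lagrangian embeddings, *Geom. Topol.* 13 (2009).

[Sh] E. Shelukhin, On the Hofer–Zehnder conjecture, *Ann. of Math.* 195 (2022).

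[Zi] W. Ziller, Geometry of the Katok examples, *Ergodic Theory Dynam. Systems* 3 (1983).
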